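# Large-data stationary solutions of the Boltzmann equation without a small-velocity truncation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary Boltzmann equation has a mild, renormalized solution of finite energy in every bounded $C^1$ domain of $\mathbb R^d$, $d\ge2$, for arbitrary inflow data with finite fluxes of mass, energy and entropy. The result covers hard spheres and hard and soft potentials with angular cutoff. The domain may contain a convex body with diffuse reflection and arbitrarily large variations of wall temperature. Previous large-data theorems in general domains removed the collisions of slow particles from the equation. We avoid this truncation by combining compensated integrability with a new $L\log L$ inequality for collision partners. The density is finite almost everywhere; we do not prove that the total mass is finite.

## 1. Introduction

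### 1.1 The problem

Let $d\ge2$, and let $\Omega_0\subset\mathbb R^d$ be a bounded domain with $C^1$ boundary $\Gamma$. Let $\mathcal O\subset\Omega_0$ be either empty or a compact convex body with $C^2$ boundary $W$. The gas occupies $\Omega=\Omega_0\setminus\mathcal O$, whose outward unit normal is $n$. Set
$$\Sigma_\pm=\{(x,v)\in\partial\Omega\times\mathbb R^d:\ \pm v\cdot n>0\},\qquad d\mu=|v\cdot n|\,d\mathcal H^{d-1}(x)\,dv .$$
Write $\Gamma_\pm$ and $W_\pm$ for the parts of $\Sigma_\pm$ over $\Gamma$ and $W$.

The collision operator is $Q=Q^+-Q^-$, where
$$Q^+(f)=\iint Bf'f'_*\,dv_*d\sigma,\qquad Q^-(f)=f\iint Bf_*\,dv_*d\sigma .$$
Here $\sigma\in\mathbb S^{d-1}$, $z=v-v_*$, and $f_*,f',f'_*$ are the values of $f$ at
$$v_*,\qquad v'=\tfrac12(v+v_*+|z|\sigma),\qquad v'_*=\tfrac12(v+v_*-|z|\sigma).$$
We assume
$$B=|z|^\gamma\, b(\sigma\cdot z/|z|),\qquad -d<\gamma<2,\qquad b\ge0,\qquad 0<\int_{\mathbb S^{d-1}}b\,d\sigma<\infty. \tag{1.1}$$

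Let $T:W\to[T_1,T_2]$ be measurable, with $0<T_1\le T_2<\infty$. The wall Maxwellian
$$M_w=(2\pi)^{-(d-1)/2}\,T^{-(d+1)/2}e^{-|v|^2/2T}$$
has unit incoming flux. We study
$$
\begin{cases}
v\cdot\nabla_xf=Q(f)&\text{in }\Omega\times\mathbb R^d,\\
f=f_{\rm in}&\text{on }\Gamma_-,\\
f=jM_w,\quad j(x)=\int_{v\cdot n>0}f\,v\cdot n\,dv&\text{on }W_-,
\end{cases}\tag{1.2}
$$
for data satisfying
$$f_{\rm in}\ge0,\qquad\int_{\Gamma_-}f_{\rm in}\,(1+|v|^2+\log_+f_{\rm in})\,d\mu<\infty. \tag{1.3}$$

### 1.2 Previous results

For the Cauchy problem, large-data existence is due to DiPerna and Lions [8]. Their proof uses bounds on mass and entropy. In the stationary problem, the corresponding balance laws control only the boundary fluxes of these quantities.

The best large-data result in general dimension is that of Arkeryd and Nouri [4]. They solve the inflow problem in $L^1$, for hard and soft forces, **with the collision operator truncated for small velocities**. Their 2025 theorem in the plane [6] still has such a truncation. They also obtained large-data solutions in special geometries: in a slab [3], and, without the truncation, between coaxial cylinders [5]. General domains have been treated for the Povzner equation, in which collisions are mollified in space; see Panferov [16].

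For the unmodified equation in general domains, the known results are perturbative. See Esposito, Guo, Kim and Marra [9] and Medina [13] for small variations of wall temperature, and Chen, Hsia and Kawagoe [7] for inflow near a Maxwellian. Ukai and Asano [18] treat slow flow past a body in an exterior domain.

### 1.3 The result

For $\xi=(x,v)\in\Sigma_-$, let $\tau(\xi)=\inf\{s>0:x+sv\notin\Omega\}$, and write
$$h^\sharp(\xi,s)=h(x+sv,v),\qquad 0\le s\le\tau(\xi).$$
Boundary values are the endpoint values along these characteristics. Put
$$\mathfrak d(f)=(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*},\qquad D(f)=\iiint B\,\mathfrak d(f)\,dv\,dv_*d\sigma,$$
using the lower semicontinuous extension when a product vanishes. Let $V=\mathbb R^d$ if $\gamma>0$, and $V=\mathbb R^d\setminus\{0\}$ if $\gamma\le0$.

**Theorem 1.** *Assume (1.1) and (1.3). There is a measurable $f\ge0$ with the following properties.*

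**(a)** *It is a mild solution of (1.2). For $\mu$-a.e. $\xi\in\Sigma_-$, both $Q^\pm(f)^\sharp(\xi,\cdot)$ belong to $L^1(0,\tau)$, and*
$$f^\sharp(\xi,t)=f^\sharp(\xi,0)+\int_0^tQ(f)^\sharp(\xi,s)\,ds,\qquad0\le t\le\tau .$$
*Both boundary conditions hold with equality $\mu$-a.e.*

**(b)** *It is a renormalized solution. For every compact $A\subset V$ we have $Q^\pm(f)/(1+f)\in L^1(\Omega\times A)$, and*
$$v\cdot\nabla_x\log(1+f)=\frac{Q(f)}{1+f}\quad\text{in }\mathcal D'(\Omega\times V).$$

**(c)** *The density $\int f(x,v)\,dv$ is finite for a.e. $x$, and*
$$\iint|v|^2f\,dx\,dv+\int_\Omega D(f)\,dx+\int_{\Sigma_+\cup\Sigma_-}(1+|v|^2)f\,d\mu<\infty .$$
*The outgoing and incoming mass fluxes agree: $\int_{\Gamma_+}f\,d\mu=\int_{\Gamma_-}f_{\rm in}\,d\mu$.*

**(d)** *If $\mathcal O=\emptyset$, then also*
$$\int_{\Gamma_+}vf\,d\mu=\int_{\Gamma_-}vf_{\rm in}\,d\mu,\qquad\int_{\Gamma_+}|v|^2f\,d\mu\le\int_{\Gamma_-}|v|^2f_{\rm in}\,d\mu,$$
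$$\frac14\int_\Omega D(f)\,dx+\int_{\Gamma_+}f\log f\,d\mu\le\int_{\Gamma_-}f_{\rm in}\log f_{\rm in}\,d\mu .$$

To my knowledge, this is the first large-data existence theorem for the stationary Boltzmann equation in general multidimensional domains with no small-velocity truncation. Taking $f_{\rm in}$ to be a drifting Maxwellian gives a steady flow past a convex body in a bounded region, at every Mach number and every Knudsen number.

**Scope.** By (c), the mass in $\{|v|\ge\delta\}$ is finite for every $\delta>0$. The theorem does not assert $f\in L^1(\Omega\times\mathbb R^d)$, which [4] obtains for the truncated equation. Under (1.3), finite mass fails already for free transport, with $f_{\rm in}=|v|^{-d}\mathbf 1_{|v|<1}$. I do not know whether it holds in Theorem 1 for better data. Uniqueness and local conservation laws are not claimed.

### 1.4 Method

The plan comes from Evans and Menegaki's work on the BGK equation on an interval [10]. They freeze the nonlinear coefficient, integrate along characteristics from the walls, and apply Schauder's theorem. Their bounds far from equilibrium use momentum conservation: the pressure is constant, so it can be estimated at the boundary.

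In several dimensions, momentum conservation says that the stress tensor $S=\int v\otimes v\,f\,dv$ is divergence free. Serre's inequality [17] then bounds the generalized pressure $(\det S)^{1/d}$ in $L^{d/(d-1)}$ by boundary fluxes. The main new step, Proposition 3, converts this bound and the entropy production into an $L\log L$ estimate for collision partners, including arbitrarily slow ones. It replaces both the missing mass bound and the missing entropy bound.

Using entropy production to obtain stationary compactness is an idea of Arkeryd and Nouri [2, 4]. The strong convergence argument is a stationary version of Lions' propagation of compactness [12]. The treatment of the wall flux is inspired by Mischler [14].

## 2. Preliminaries

We write $s\wedge t=\min(s,t)$, and $\mathbb B_r$ for the open ball of radius $r$ centred at $0$.

**Characteristics.** By the area formula,
$$\iint_{\Omega\times\mathbb R^d}h\,dx\,dv=\int_{\Sigma_-}\int_0^\tau h^\sharp\,ds\,d\mu, \tag{2.1}$$
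and the exit map $\Sigma_-\to\Sigma_+$ is a $\mu$-preserving bijection up to null sets. This gives Green's formula for functions that are absolutely continuous along characteristics. Since $\mathcal O$ is convex, a characteristic ending in $W_+$ starts on $\Gamma$.

**Collisions.** Let $\chi_r=\mathbf 1_{\{|v|^2+|v_*|^2\le r^2\}}$. The measures $B\,dv\,dv_*d\sigma$ and $\chi_rB\,dv\,dv_*d\sigma$ are invariant under
$$(v,v_*,\sigma)\mapsto(v_*,v,-\sigma),\qquad(v,v_*,\sigma)\mapsto(v',v'_*,z/|z|). \tag{2.2}$$
Define $Q_r^+$ and $D_r$ by replacing $B$ with $\chi_rB$, and put
$$\nu_r(g)=\iint\chi_rBg_*\,dv_*d\sigma,\qquad Q_r(g)=Q_r^+(g)-g\,\nu_r(g).$$
If $0\le g\le L$, then $Q_r^+(g)$ and $\nu_r(g)$ are bounded by a constant $C(r,L)$. They vanish for $|v|>r$ and depend only on $g|_{\mathbb B_r}$. By (2.2), $Q_r(g)$ is orthogonal to $1$, $v$ and $|v|^2$. If $g$ is also bounded away from zero on $\mathbb B_r$, then $\int Q_r(g)\log g\,dv=-\frac14D_r(g)$.

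For every $K>1$ we have the elementary inequalities used in [8]:
$$gg_*\le Kg'g'_*+\frac{\mathfrak d(g)}{\log K},\qquad g'g'_*\le Kgg_*+\frac{\mathfrak d(g)}{\log K}. \tag{2.3}$$

**Three published results.**

**(S) Compensated integrability** [17, Theorem 2.3, applied in a large ball]. Let $S$ be a bounded, compactly supported field of nonnegative symmetric matrices on $\mathbb R^d$ whose row-wise divergence is a finite measure. Then
$$\int(\det S)^{1/(d-1)}dx\le C_d\,\|\operatorname{Div}S\|_{\mathcal M}^{d/(d-1)}.$$

**(A) Velocity averaging** [11]. Suppose that $(g_k)$ and $(v\cdot\nabla_xg_k)$ are weakly relatively compact in $L^1(\mathbb R^{2d})$ and supported in a fixed compact set. Then $(\int g_k\,dv)$ is relatively compact in $L^1(\mathbb R^d)$.

**(L) Regularity of the gain term** [12; 15, Theorem 3.1]. For a kernel $\Phi(|z|)\tilde b(\sigma\cdot z/|z|)$ with $\Phi\in C_c^\infty(0,\infty)$ and $\tilde b\in C_c^\infty(-1,1)$, the bilinear gain operator is bounded from $L^1\times L^2$ to $H^{(d-1)/2}$.

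We use (A) and (L) through the following standard consequence.

**Lemma 2.** *Let $0\le g_k\le L$ on $\Omega\times\mathbb B_r$. Suppose that $(v\cdot\nabla_xg_k)$ is weakly relatively compact in $L^1(\Omega\times A)$ for every compact $A\subset\mathbb B_r\setminus\{0\}$. Then $(\nu_r(g_k))$ and $(Q_r^+(g_k))$ are relatively compact in $L^1(\Omega\times\mathbb R^d)$.*

*Proof.* Extract a weak-* limit $g$. Apply (A) to $\zeta(x)\psi(v)g_k$, where $\zeta\in C_c^\infty(\Omega)$ and $\psi$ ranges over a countable subset of $C_c^\infty(\mathbb B_r\setminus\{0\})$ that is dense in $L^1(\mathbb B_r)$. A diagonal subsequence satisfies $g_k(x,\cdot)\rightharpoonup g(x,\cdot)$ weak-* for a.e. $x$.

Fix such an $x$. Then $\nu_r(g_k)\to\nu_r(g)$ pointwise in $v$. Also $g_k\otimes g_k\rightharpoonup g\otimes g$ weak-*. The identity
$$\int Q_r^+(g_k)\,\psi\,dv=\iiint\chi_rB\,g_kg_{k*}\,\psi(v')\,dv\,dv_*d\sigma$$
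therefore shows that $Q_r^+(g_k)\rightharpoonup Q_r^+(g)$ weakly in $L^1_v$.

In this identity, approximate $\chi_rB$ in $L^1(dv\,dv_*d\sigma)$ by finite sums of kernels $\varphi_1(v)\varphi_2(v_*)\Phi\tilde b$. Here the $\varphi_i$ are bounded and supported in $\mathbb B_r$, and $\Phi,\tilde b$ are as in (L). An error $\eta$ in the kernel changes the gain term by at most $L^2\eta$ in $L^1_v$. For each approximate kernel, the gain terms are supported in $\mathbb B_{2r}$ and, by (L), bounded in $H^{(d-1)/2}$.

Thus $(Q_r^+(g_k))$ is totally bounded in $L^1_v$, and so it converges strongly. Dominated convergence in $x$ finishes the proof. ∎

## 3. An $L\log L$ inequality for collision partners

For a function $F(v)\ge0$, put
$$S(F)=\int v\otimes v\,F\,dv,\qquad e(F)=\int|v|^2F\,dv,\qquad P(F)=(\det S(F))^{1/d}.$$
Let $m=\gamma$ if $\gamma>0$, and $m=1$ otherwise.

**Proposition 3.** *For each $R\ge1$ there is $C=C(R,d,\gamma,b)$ such that every bounded $F>0$ with $e(F)<\infty$ satisfies*
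$$\iint_{\mathbb B_R\times\mathbb B_R}|v-v_*|^m\,(F\wedge1)\,F_*\log_+F_*\,dv\,dv_*\le C\Big(1+e(F)+P(F)^{\frac d{d-1}}+D_{4R}(F)\Big).$$

The right side involves neither the mass nor the entropy of $F$. The idea is that if $F(v_*)=\lambda$ is large, then either collisions with $v_*$ produce much entropy, or $F$ reaches nearly the same power of $\lambda$ on a set of substantial volume. The second alternative makes $P(F)$ large.

*Proof.* Write $e=e(F)$ and $P=P(F)$. Set $\varepsilon=\min(m/2,1/d)$. Choose $a\in(0,\frac12)$ so close to $\frac12$ that
$$a':=\varepsilon+(1-\varepsilon)a\quad\text{satisfies}\quad a+a'>1.$$
Note that $a'<1$. Choose an integer $N\ge3$ so large that $\theta=1-2/N$ satisfies
$$\theta(a+a')>1. \tag{3.1}$$

**Step 1: pressure controls small powers of $F$.** Every bounded measurable set $E$ satisfies
$$\det\int_Ev\otimes v\,dv\ge c_d|E|^{d+2}.$$
Indeed, if $|E|>0$, a linear map of determinant one makes the matrix a multiple of the identity. Its trace is then $\int_E|v|^2dv\ge c|E|^{1+2/d}$.

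Apply this to $E_t=\{F>t\}\cap\mathbb B_{3R}$. Since $S(F)\ge t\int_{E_t}v\otimes v\,dv$ and $d/(d+2)\ge\frac12$,
$$|E_t|\le C\min\{1,(P/t)^{d/(d+2)}\}\le C\min\{1,(P/t)^{1/2}\}.$$
Integrating against $at^{a-1}dt$, and then using Hölder's inequality, gives
$$\int_{\mathbb B_{3R}}F^a\,dv\le CP^a,\qquad\int_{\mathbb B_{3R}}|v|^{2\varepsilon}F^{a'}dv\le Ce^\varepsilon P^{(1-\varepsilon)a}. \tag{3.2}$$

**Step 2: a change of variables.** Choose $\delta>0$ such that $b_0=(b\wedge1)\mathbf 1_{[-1+\delta,1-\delta]}$ has positive integral over the sphere. For fixed $v_*$ and every measurable $h\ge0$,
$$\int_{|z|<2R}\int|z|^m\,b_0\,\big(h(v')+h(v'_*)\big)\,d\sigma\,dv\le C\int_{|z|<2R}|z|^mh(v)\,dv. \tag{3.3}$$

To prove this we use the change of variables of [1]. For fixed $\sigma$, put $w=v'-v_*=\frac12(z+|z|\sigma)$. Where $b_0\ne0$, the map $z\mapsto w$ is injective, because $|z|=|w|^2/(w\cdot\sigma)$. Its Jacobian is $2^{-d}(1+\sigma\cdot z/|z|)\ge2^{-d}\delta$, and
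$$\sqrt{\delta/2}\,|z|\le|w|\le|z|.$$
Since $b_0\le1$, this bounds the term with $h(v')$. For $h(v'_*)$, replace $\sigma$ by $-\sigma$.

**Step 3: raising the level.** Fix $v_*\in\mathbb B_R$ with $\lambda:=F(v_*)>1$. For $0\le i\le N-2$, define
$$h_i=(\lambda^{-i/N}F)\wedge1,\qquad u_i=\int_{|z|<2R}|z|^mh_i(v)\,dv.$$
Use the first inequality of (2.3) with $K=\lambda^{1/N}$, and divide by $\lambda^{1+i/N}$. This gives
$$\lambda^{-i/N}F\le\lambda^{(1-N-i)/N}F'F'_*+\frac{N\,\mathfrak d(F)}{\lambda\log\lambda}.$$
For $i\le N-3$ we have $1-N-i\le-2(i+1)$. Also $(st)\wedge1\le(s\wedge1)+(t\wedge1)$ for $s,t\ge0$. Hence
$$h_i(v)\le h_{i+1}(v')+h_{i+1}(v'_*)+\frac{N\,\mathfrak d(F)}{\lambda\log\lambda}.$$

Integrate against $|z|^mb_0\,d\sigma\,dv$ over $|z|<2R$. On this set $|z|^mb_0\le CB$, since $m\ge\gamma$. By (3.3),
$$u_i\le Cu_{i+1}+\frac{C\,\mathcal E(v_*)}{\lambda\log\lambda},\qquad\mathcal E(v_*):=\iint\chi_{4R}B\,\mathfrak d(F)\,dv\,d\sigma .$$
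Iterating from $i=0$ to $i=N-3$ yields
$$\lambda\log\lambda\;u_0\le C\lambda\log\lambda\;u_{N-2}+C\,\mathcal E(v_*). \tag{3.4}$$

**Step 4: the top level.** We have $h_{N-2}\le(\lambda^{-\theta}F)^s$ for every $s\in[0,1]$. Also $|z|^m\le C(|v|^{2\varepsilon}+|v_*|^{2\varepsilon})$ for $|z|<2R$. Therefore
$$u_{N-2}\le C\lambda^{-\theta a'}\int_{\mathbb B_{3R}}|v|^{2\varepsilon}F^{a'}dv+C|v_*|^{2\varepsilon}\lambda^{-\theta a}\int_{\mathbb B_{3R}}F^a\,dv.$$
By (3.1),
$$\lambda^{1-\theta a'}\log\lambda\le C\lambda^a,\qquad\lambda^{1-\theta a}\log\lambda\le C\lambda^{a'}.$$

Now integrate (3.4) over $\{v_*\in\mathbb B_R:F_*>1\}$ and use (3.2). The left side of the proposition is at most
$$Ce^\varepsilon P^{(2-\varepsilon)a}+CD_{4R}(F).$$
Young's inequality gives $e^\varepsilon P^{(2-\varepsilon)a}\le e+P^{(2-\varepsilon)a/(1-\varepsilon)}$. Finally,
$$\frac{(2-\varepsilon)a}{1-\varepsilon}<\frac1{1-\varepsilon}\le\frac d{d-1}.\qquad∎$$

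## 4. Approximate solutions

Let $M(v)=e^{-|v|^2}$. For integers $k\ge1$, put
$$f_{\rm in}^k=(f_{\rm in}\wedge k)\mathbf 1_{|v|\le k}+M/k.$$

**Lemma 4.** *There is a function $f_k$, absolutely continuous along a.e. characteristic, such that*
$$v\cdot\nabla_xf_k+\frac{f_k-M}{k}=Q_k(F_k),\qquad F_k:=f_k\wedge k. \tag{4.1}$$
*It satisfies $f_k=f_{\rm in}^k$ on $\Gamma_-$ and $f_k=j_kM_w$ on $W_-$, where $j_k=\int_{v\cdot n>0}f_k\,v\cdot n\,dv$. It lies between two positive Gaussians in $v$, which depend on $k$.*

*Proof.* Given $0\le g\le k$ on $\Omega\times\mathbb B_k$, freeze the collision coefficients and solve
$$v\cdot\nabla_xf=Q_k^+(g)-(f\wedge k)\,\nu_k(g)+\frac{M-f}k. \tag{4.2}$$
Along each characteristic this is a scalar ODE, globally Lipschitz in $f$. Solve it first on the characteristics starting in $\Gamma_-$, with initial value $f_{\rm in}^k$. This determines $f$ on $W_+$, and hence $j$. Then solve it on those starting in $W_-$, with initial value $jM_w$.

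Let $C_k$ bound $Q_k^+(g)$ and $\nu_k(g)$ for all such $g$. By comparison,
$$\min\Big\{f^\sharp(\xi,0),\frac M{1+kC_k}\Big\}\le f^\sharp(\xi,s)\le\max\big\{f^\sharp(\xi,0),\,M+kC_k\mathbf 1_{|v|\le k}\big\}.$$
Applied on $\Gamma_-$, this bounds $j$ between two positive constants. It follows that $f$ lies between two positive Gaussians, and that $|v\cdot\nabla_xf|\le\Lambda_k$ for some constant $\Lambda_k$. All these bounds are independent of $g$.

Thus $\mathcal Tg=(f\wedge k)|_{\Omega\times\mathbb B_k}$ maps the nonempty closed convex set
$$\mathcal K=\{g\in L^1(\Omega\times\mathbb B_k):\ 0\le g\le k,\ |v\cdot\nabla_xg|\le\Lambda_k\}$$
into itself.

Let $f,\tilde f$ correspond to $g,\tilde g\in\mathcal K$, and set
$$\Delta=|Q_k^+(g)-Q_k^+(\tilde g)|+k\,|\nu_k(g)-\nu_k(\tilde g)|.$$
The right side of (4.2) is nonincreasing in $f$, so
$$\sup_s|f-\tilde f|^\sharp(\xi,s)\le|f-\tilde f|^\sharp(\xi,0)+\int_0^\tau\Delta^\sharp\,ds.$$
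Integrating over $\Gamma_-$ gives $\|j-\tilde j\|_{L^1(W)}\le\|\Delta\|_{L^1}$. Integrating over $\Sigma_-$, and using (2.1) and $|v|\tau\le\operatorname{diam}\Omega$, then gives
$$\iint|v|\,|f-\tilde f|\,dx\,dv\le2\operatorname{diam}(\Omega)\,\|\Delta\|_{L^1}. \tag{4.3}$$

A sequence in $\mathcal K$ that converges in this weighted norm also converges in $L^1$, because it is uniformly bounded. The maps $Q_k^+$ and $\nu_k$ are $L^1$-continuous on $\mathcal K$, and their ranges are relatively compact by Lemma 2. By (4.3), $\mathcal T$ is continuous with relatively compact range. Schauder's theorem gives a fixed point, and the associated $f$ solves (4.1). ∎

## 5. Uniform estimates

From now on, constants are independent of $k$. The Gaussian bounds justify all uses of Green's formula in this section.

**Lemma 5.** *We have*
$$\int_{\Sigma_+\cup\Sigma_-}(1+|v|^2)f_k\,d\mu+\int_\Omega\Big(e(f_k)+P(f_k)^{\frac d{d-1}}\Big)dx\le C, \tag{5.1}$$
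$$\int_\Omega D_k(F_k)\,dx+\int_{\Gamma_+}f_k\log_+F_k\,d\mu+\int_{W_+}f_k\log_+\frac{F_k}{j_k}\,d\mu\le C, \tag{5.2}$$
$$\frac1k\iint(1+|v|^2)f_k\,dx\,dv\longrightarrow0. \tag{5.3}$$

*Proof.* **Mass, momentum and energy.** Put $J_k=\int_Wj_k$. The net mass flux through $W$ vanishes. Testing (4.1) with $1$ and $|v|^2$ therefore gives
$$\int_{\Gamma_+}f_k\,d\mu+\frac1k\iint f_k=\int_{\Gamma_-}f_{\rm in}^k\,d\mu+\frac1k\iint M\le C, \tag{5.4}$$
$$\int_{\Sigma_+}|v|^2f_k\,d\mu+\frac1k\iint|v|^2f_k=\int_{\Sigma_-}|v|^2f_k\,d\mu+\frac1k\iint|v|^2M\le C(1+J_k). \tag{5.5}$$
Testing with $\phi(x)\cdot v$, for $\phi\in C^1(\overline\Omega;\mathbb R^d)$, gives
$$\int_\Omega S(f_k):\nabla\phi\,dx=\int_{\partial\Omega}\int(\phi\cdot v)(v\cdot n)f_k\,dv\,d\mathcal H^{d-1}+\frac1k\iint(\phi\cdot v)f_k. \tag{5.6}$$

If $\mathcal O\ne\emptyset$, take $\phi=\nabla\operatorname{dist}(\cdot,\mathcal O)$. This field is $C^1$ on $\overline\Omega$, with $|\phi|=1$ and $\phi=-n$ on $W$. By convexity, $\nabla\phi\ge0$. Hence
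$$\sqrt{\frac{\pi T_1}2}\,J_k\le\int_W\int(v\cdot n)^2f_k\le\int_{\Gamma_+\cup\Gamma_-}|v|f_k\,d\mu+\frac1k\iint|v|f_k\le C\sqrt{1+J_k}.$$
The first inequality uses only the particles emitted by the wall. The last follows from Cauchy–Schwarz, (5.4) and (5.5). Thus $J_k\le C$, which proves the boundary estimate in (5.1).

Now (5.6) gives
$$\Big|\int_\Omega S(f_k):\nabla\phi\,dx\Big|\le C\|\phi\|_{L^\infty(\Omega)}\quad\text{for every }\phi.$$
The choice $\phi=x$ bounds $\int e(f_k)\,dx$. The same inequality bounds $\operatorname{Div}(\mathbf 1_\Omega S(f_k))$ as a measure on $\mathbb R^d$. Applying (S) completes (5.1).

**Entropy.** Let $H_k(t)=t\log(t\wedge k)-(t\wedge k)$, so that $H_k'(t)=\log(t\wedge k)$. Testing (4.1) with $\log F_k$ gives
$$
\begin{aligned}
&\int_{\Sigma_+}H_k(f_k)\,d\mu-\int_{\Sigma_-}H_k(f_k)\,d\mu+\frac14\int_\Omega D_k(F_k)\,dx+I_k\\
&\qquad=\frac1k\iint|v|^2(f_k-M)\le\frac Ck,
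\end{aligned}\tag{5.7}
$$
where $I_k=k^{-1}\iint(f_k-M)\log(F_k/M)$. The integrand of $I_k$ is nonnegative because $M\le k$.

We shall use the inequality
$$t\log_+(s/t)\le|v|\,t+se^{-|v|}\qquad(s,t>0), \tag{5.8}$$
which follows from $\log u\le u$ with $u=se^{-|v|}/t$.

On $\Gamma_-$, assumption (1.3) gives $\int H_k(f_k)\,d\mu\le C$. On $\Gamma_+$, (5.1) and (5.8) with $s=1$ give
$$\int_{\Gamma_+}H_k(f_k)\,d\mu\ge\int_{\Gamma_+}f_k\log_+F_k\,d\mu-C.$$

On the wall, put $\kappa=j_k\wedge k$. Since $F_k\le C\kappa$ on $W_-$,
$$\int_{W_-}H_k(f_k)\,d\mu\le\int_Wj_k\log\kappa+C.$$
On $W_+$ we have $\log_+(\kappa/F_k)\le\log_+(j_k/f_k)$, and $\kappa\le j_k$. Using (5.8) with $s=j_k$, we obtain
$$\int_{W_+}H_k(f_k)\,d\mu\ge\int_Wj_k\log\kappa+\int_{W_+}f_k\log_+\frac{F_k}{j_k}\,d\mu-C.$$
The terms $\int_Wj_k\log\kappa$ cancel in (5.7). This proves (5.2), and also $I_k\le C$.

Finally, let $k\ge L\ge2$. The bound on $I_k$ gives $k^{-1}\iint_{f_k>L}f_k\le C/\log L$. The energy bound gives $\iint_{f_k\le L}f_k\le CL$. Letting $k\to\infty$ and then $L\to\infty$ shows that $k^{-1}\iint f_k\to0$. With (5.1), this proves (5.3). ∎

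## 6. Uniform integrability of the collision terms

Fix a compact set $A\subset V$. Equip
$$X=\Omega\times A\times\mathbb R^d\times\mathbb S^{d-1}$$
with the measure $d\omega=B\,dx\,dv\,dv_*d\sigma$. The sets $X_R=X\cap\{|v_*|<R\}$ have finite measure. Define the renormalized loss and gain integrands
$$\ell_k=\frac{\chi_kF_kF_{k*}}{1+f_k},\qquad p_k=\frac{\chi_kF_k'F_{k*}'}{1+f_k}.$$

**Lemma 6.** *For every $\eta>0$ there are $R$ and $\Lambda$, with $A\subset\mathbb B_R$, such that*
$$\limsup_{k\to\infty}\int_X(\ell_k+p_k-\Lambda\mathbf 1_{X_R})_+\,d\omega\le\eta. \tag{6.1}$$
*In particular, $(\ell_k)$ and $(p_k)$ are uniformly integrable and tight, and so weakly relatively compact in $L^1(\omega)$.*

*Proof.* We first treat $\ell_k\le(F_k\wedge1)F_{k*}$, by removing three regions.

*Large $v_*$.* Take $R\ge1$ with $A\subset\mathbb B_{R/2}$. For $|v_*|\ge R$ we have $|z|^\gamma\le CR^{\gamma-2}|v_*|^2$. By (5.1), this region contributes at most $C_AR^{\gamma-2}$.

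*Small relative velocity, only when $\gamma\le0$.* Let $0<r<\frac12\operatorname{dist}(0,A)$. On $\{|z|<r\}$ we have $|v_*|\ge\frac12\operatorname{dist}(0,A)$. Integrating first in $v$ and using (5.1), this region contributes at most $C_Ar^{d+\gamma}$.

*Large $F_{k*}$.* On the remaining set, $|z|^\gamma\le C_r|z|^m$. Apply Proposition 3 to $F_k(x,\cdot)$ and integrate in $x$. For $k\ge4R$, the right side is bounded by (5.1) and (5.2), because $F_k\le f_k$. Hence the part where $F_{k*}>L$ contributes at most $C_{R,r}/\log L$.

Choose $R$ large, then $r$ small, then $L$ large. The three contributions become arbitrarily small, and elsewhere $\ell_k\le L\mathbf 1_{X_R}$.

For the gain term, (2.3) gives
$$p_k\le K\ell_k+\frac{\chi_k\,\mathfrak d(F_k)}{\log K}.$$
By (5.2), the last term has integral at most $C/\log K$. Choose $K$ first, and then apply the bound for $\ell_k$. This proves (6.1). ∎

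## 7. Strong convergence

Put $y_k=\log(1+f_k)$. By (4.1),
$$v\cdot\nabla_xy_k=\iint(p_k-\ell_k)B\,dv_*d\sigma+\frac{M-f_k}{k(1+f_k)}. \tag{7.1}$$
The last term is at most $1/k$ in absolute value. By Lemma 6, $(v\cdot\nabla_xy_k)$ is weakly relatively compact in $L^1(\Omega\times A)$ for every compact $A\subset V$.

**Step 1: compact coefficients.** For integers $k\ge L$, set
$$q_k^L=Q_L^+(f_k\wedge L),\qquad c_k^L=\nu_L(f_k\wedge L).$$
Since $|v\cdot\nabla_x(f_k\wedge L)|\le(1+L)|v\cdot\nabla_xy_k|$, Lemma 2 applies. After a diagonal extraction, $q_k^L$ and $c_k^L$ converge in $L^1$ as $k\to\infty$, for every $L$.

Rewrite (7.1) as
$$v\cdot\nabla_xy_k=q_k^Le^{-y_k}-c_k^L(1-e^{-y_k})+r_k^L, \tag{7.2}$$
where
$$r_k^L=\frac{Q_k^+(F_k)-q_k^L}{1+f_k}-\frac{F_k\big(\nu_k(F_k)-c_k^L\big)}{1+f_k}+\frac{c_k^L(f_k-F_k)}{1+f_k}+\frac{M-f_k}{k(1+f_k)}.$$

**Step 2: the remainder is small.** We claim that, for every compact $A\subset V$,
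$$\lim_{L\to\infty}\limsup_{k\to\infty}\|r_k^L\|_{L^1(\Omega\times A)}=0. \tag{7.3}$$

By the energy bound, $|\{f_k>L\}|\le C\delta^d+C/(L\delta^2)$ for every $\delta>0$. Thus
$$\sup_k|\{(x,v):f_k>L\}|\to0\quad\text{as }L\to\infty. \tag{7.4}$$
The last two terms of $r_k^L$ are bounded by $C_L\mathbf 1_{f_k>k}+1/k$. For fixed $L$ they therefore tend to zero in $L^1(\Omega\times A)$.

The first two terms have total norm at most $\int_{E_{k,L}}(p_k+\ell_k)\,d\omega$, where
$$E_{k,L}=\{\chi_L=0\}\cup\{\max(f_{k*},f_k',f_{k*}')>L\}\subset X.$$
Given $\eta$, take $R$ and $\Lambda$ from Lemma 6. Then $\chi_{2R}=1$ on $X_R$. For $L\ge2R$, the symmetries (2.2) of $\chi_{2R}B\,dv\,dv_*d\sigma$ give
$$\omega(E_{k,L}\cap X_R)\le C_R\,|\{f_k>L\}|.$$
Hence, by (6.1),
$$\limsup_k\int_{E_{k,L}}(p_k+\ell_k)\,d\omega\le\eta+\Lambda C_R\sup_k|\{f_k>L\}|.$$
Together with (7.4), this proves (7.3).

**Step 3: contraction along characteristics.** For $q,c\ge0$, the function $y\mapsto qe^{-y}-c(1-e^{-y})$ is nonincreasing. Since $y_k\ge0$, equation (7.2) implies
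$$
\begin{aligned}
Z_{k,l}(\xi)&:=\sup_s|y_k-y_l|^\sharp(\xi,s)-|y_k-y_l|^\sharp(\xi,0)\\
&\le\int_0^\tau\big(|q_k^L-q_l^L|+|c_k^L-c_l^L|+|r_k^L|+|r_l^L|\big)^\sharp ds.
\end{aligned}
$$
Integrate using (2.1), let $k,l\to\infty$, and then let $L\to\infty$. Steps 1 and 2 give
$$\int_{\Sigma_-\cap\{v\in A\}}Z_{k,l}\,d\mu\longrightarrow0.$$

Suppose the initial values $y_k^\sharp(\xi,0)$ converge a.e. to a finite limit on a set $\Sigma'\subset\Sigma_-$. Then $\sup_s|y_k-y_l|^\sharp\to0$ in measure on $\Sigma'\cap\{v\in A\}$. Taking a rapidly Cauchy subsequence and exhausting $V$ by compact sets, we conclude:

> **(∗)** Along a subsequence, $y_k$ and $f_k$ converge uniformly on a.e. characteristic starting in $\Sigma'$.

Since $f_{\rm in}^k\to f_{\rm in}$ a.e., this applies to $\Sigma'=\Gamma_-$. Call the limit $f$. In particular, $f_k\to f$ a.e. on $W_+$.

**Step 4: the wall.** Define $j=\int_{v\cdot n>0}f\,v\cdot n\,dv$. By Fatou's lemma, $j\in L^1(W)$.

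Fix $\Lambda>0$. For $k\ge L>\Lambda$, estimate (5.2) gives
$$\int_{W_+}\mathbf 1_{j_k\le\Lambda}\,\mathbf 1_{f_k>L}\,f_k\,d\mu\le\frac C{\log(L/\Lambda)}.$$
Large velocities are controlled by (5.1). Thus $\mathbf 1_{j_k\le\Lambda}|f_k-f|$ is uniformly integrable and tight on $W_+$, and it tends to zero a.e. By Vitali's theorem,
$$\int_W\mathbf 1_{j_k\le\Lambda}\,|j_k-j|\to0.$$
The set $\{j_k>\Lambda\}$ has surface measure at most $C/\Lambda$. Hence $j_k\to j$ in measure, and a.e. along a subsequence.

The initial values $j_kM_w$ on $W_-$ therefore converge a.e. to $jM_w$. So (∗) applies to $\Sigma'=W_-$ as well.

We have found a subsequence that converges uniformly on almost every characteristic. Its limit $f$ is measurable, is finite and continuous along these characteristics, and satisfies both boundary conditions. Moreover, $f_k\to f$ and $F_k\to f$ a.e. in $\Omega\times\mathbb R^d$ and on $\Sigma_\pm$.

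## 8. Proof of Theorem 1

**Parts (a) and (b).** By (2.2), the a.e. convergence of $F_k$ implies
$$\ell_k\to\frac{ff_*}{1+f},\qquad p_k\to\frac{f'f'_*}{1+f}\qquad\omega\text{-a.e.}$$
By Lemma 6 and Vitali's theorem, both limits hold in $L^1(\omega)$. Thus $Q^\pm(f)/(1+f)\in L^1(\Omega\times A)$, and (7.1) gives
$$v\cdot\nabla_xy_k\to\frac{Q(f)}{1+f}\quad\text{in }L^1(\Omega\times A).$$
By (2.1), after a further extraction this convergence holds in $L^1(0,\tau)$ on a.e. characteristic. Therefore
$$\log(1+f^\sharp(\xi,t))=\log(1+f^\sharp(\xi,0))+\int_0^t\Big(\frac{Q(f)}{1+f}\Big)^\sharp ds. \tag{8.1}$$

Fatou's lemma gives $|v|^2f\in L^1$. Since $\log(1+f)\le\log(1+|v|^{-2})+|v|^2f$, the function $\log(1+f)$ is locally integrable. Hence (8.1) proves (b).

On a.e. characteristic, $f^\sharp$ is bounded and $(Q^\pm(f)/(1+f))^\sharp$ is integrable. So $Q^\pm(f)^\sharp$ is integrable, and the chain rule turns (8.1) into (a).

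**Part (c).** The integral bounds follow from (5.1), (5.2) and Fatou's lemma.

For a.e. $x$, we have $e(f(x,\cdot))<\infty$, and $Q^-(f)(x,v)<\infty$ for a.e. $v$. Either $f(x,\cdot)=0$ a.e., or there is $v\ne0$ with $f(x,v)>0$ and
$$\int|v-v_*|^\gamma f(x,v_*)\,dv_*<\infty.$$
In the second case $f(x,\cdot)$ is integrable near $0$, and the energy controls the rest. So the density is finite a.e.

By (5.1) and (5.2), $(1+|v|)f_k$ is uniformly integrable and tight on $\Gamma_+$. Hence
$$(1+|v|)f_k\to(1+|v|)f\quad\text{in }L^1(\Gamma_+,\mu). \tag{8.2}$$
Passing to the limit in (5.4), using (5.3), gives the equality of the mass fluxes.

**Part (d).** Let $\mathcal O=\emptyset$. The momentum identity follows from (5.6) with constant $\phi$, together with (5.3) and (8.2). The energy inequality follows from (5.5) and Fatou's lemma.

In (5.7), dominated convergence gives
$$\int_{\Gamma_-}H_k(f_{\rm in}^k)\,d\mu\to\int_{\Gamma_-}(f_{\rm in}\log f_{\rm in}-f_{\rm in})\,d\mu.$$
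On $\Gamma_+$, (5.8) gives $H_k(f_k)\ge-(1+|v|)f_k-e^{-|v|}$. This lower bound converges in $L^1$ by (8.2), so Fatou's lemma applies. Dropping $I_k\ge0$ and using the equality of the mass fluxes gives the entropy inequality. ∎

**Remark (equilibrium data).** Let $\mathcal O=\emptyset$, and let $f_{\rm in}$ be the restriction of a global Maxwellian $\mathcal M$. Parts (c) and (d) give
$$\frac14\int_\Omega D(f)\,dx+\int_{\Gamma_+}\Big(f\log\frac f{\mathcal M}-f+\mathcal M\Big)d\mu\le0.$$
Hence $D(f)=0$, so $Q(f)=0$, and (a) gives $f=\mathcal M$. For equilibrium data, the class of solutions in Theorem 1 thus contains only the equilibrium.
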